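\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Highly degenerate curvature flows for all time]{Highly degenerate curvature flows\\ of arbitrary convex bodies for all time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the entire evolution of an arbitrary convex body under the harmonic mean curvature flow and, in every dimension, under the $Q_k$ flows. Each face moves by a lower dimensional flow until it vanishes, and the rest of the boundary is instantly smooth and strictly convex. All faces vanish before the body does, and the body then shrinks to a round point. We find the optimal regularity at the boundary of a flat side throughout its lifetime, and the order of contact at the moment it disappears.
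\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the \emph{harmonic mean curvature flow}
\begin{equation}
\frac{\partial P}{\partial t}=\frac KH\,\mathbf n \tag{HMCF}
\end{equation}
of a compact convex surface $\Sigma_0\subset\R^3$ with inner normal $\mathbf n$. It is the case $n=k=2$ of the \emph{$Q_k$ flow} in $\R^{n+1}$, $1\le k\le n$, whose speed is the quotient $Q_k=\sigma_k/\sigma_{k-1}$ of elementary symmetric functions of the principal curvatures.

Smooth strictly convex hypersurfaces shrink to round points under these flows, by work of Andrews \cite{A1,A3}. Dieter \cite{Di} treated smooth weakly convex data with $\sigma_{k-1}>0$. Flat sides were first studied by Caputo and Daskalopoulos \cite{CD}. Write the surface near a flat side as a graph $z=h(y)\ge0$, and put $g=h^p$ with $0<p<1$. They assume that $g$ is smooth up to the boundary $\Gamma_0$ of the flat side, and that there
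\begin{equation}
|Dg|\ge\lambda,\qquad g_{\tau\tau}\ge\lambda \tag{$\star$}
\end{equation}
for some $\lambda>0$ and all unit vectors $\tau$ tangent to the level sets of $g$. They prove that, for a short time, the HMCF preserves this structure and moves the interface by curve shortening.

Caputo, Daskalopoulos and Sesum \cite{CDS} extended this short time result to the $Q_k$ flow and constructed viscosity solutions from $C^{1,1}$ data. They asked whether $\Sigma_t\setminus\Sigma_0$ is always strictly convex, whether $\Sigma_t$ becomes strictly convex before extinction, and whether it shrinks to a point. Andrews, McCoy and Zheng \cite{AMZ} constructed generalized solutions from arbitrary convex data and characterized the speeds for which flat sides persist. For the Gauss curvature flow, where the degeneracy is of a different type, long time regularity of the interface is proved in \cite{DL,HWZ}.

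We remove the restriction to short times and all assumptions on the initial body, and we answer the three questions affirmatively. A \emph{face} of a convex body is its intersection with a supporting hyperplane. Viscosity solutions are recalled in section \ref{s:supp}.

\begin{main}
Let $1\le k\le n$ and let $\Omega\subset\R^{n+1}$ be any compact convex set with nonempty interior. Let $\Sigma_t=\partial\Omega_t$, $0\le t<T$, be the viscosity solution of the $Q_k$ flow starting from it.
\begin{enumerate}
\item[(i)] Let $F=\Omega\cap\Pi$ be a face of codimension $i$ in $\R^{n+1}$. If $i<k$, then $\Omega_t\cap\Pi$ is the solution $F_t$ of the $Q_{k-i}$ flow in the affine hull of $F$, up to the time $T(F)$ at which $F_t$ becomes a point, and is empty afterwards. If $i\ge k$, then $\Omega_t\cap\Pi$ is empty for all $t>0$, and we put $T(F)=0$.
\item[(ii)] For $0<t<T$, the set $\Sigma_t\setminus\Sigma_0$ is smooth, has positive principal curvatures, and moves by the flow in the classical sense.
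\item[(iii)] The maximum $T_*$ of $T(F)$ over all faces exists, and $T_*<T$. For $t>T_*$ the hypersurface $\Sigma_t$ is smooth and strictly convex, and it shrinks to a round point as $t\to T$.
\item[(iv)] If $k=n$, then $T=V_2(\Omega)/2\pi$ and $T(F)=V_2(F)/2\pi$, where $V_2$ is the second intrinsic volume.
\end{enumerate}
\end{main}

Thus under the HMCF in $\R^3$ a flat side of area $A$ moves by curve shortening for exactly the time $A/2\pi$, while the surface lives for the time $|\Sigma_0|/4\pi$.

We turn to the regularity at the interface. Let $k\ge2$ and $\Omega\subset\{(y,z)\in\R^n\times\R:z\ge0\}$. Let $F=\Omega\cap\{z=0\}$ be a \emph{flat side}, that is, a face of dimension $n$, and put $\Gamma_t=\partial F_t$. In the next two theorems we assume that $\Gamma_0$ contains no convex set of dimension $n-k+2$. This is automatic for $k=2$, and in particular for surfaces. In general it holds from some time before $T(F)$ on, by (iii) applied to $F$. It makes $\Gamma_t$ smooth and strictly convex for $0<t<T(F)$.

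Let $z=h(y,t)$ be the lower boundary of $\Omega_t$. Let $d$ be the distance from $y$ to $F_t$, and $\vartheta$ the outer normal of $\Gamma_t$ at the nearest point. We write $a\asymp b$ if $a/b$ lies between two positive constants.

\begin{theorem}\label{t:int}
The following hold for $0<t<T(F)$ and small $d>0$, with constants locally uniform in $t$.
\begin{enumerate}
\item[(a)] $\Sigma_t$ is $C^1$ near $F_t$, and $0<h\le d\exp(-c|\log d|^{1/2})$. If $\Omega$ is a right circular cylinder with base $F$, then also $h\ge d\exp(-C|\log d|^{1/2})$, so $\Sigma_t$ is not $C^{1,\gamma}$ for any $\gamma>0$.
\item[(b)] Suppose that $\Gamma_0\in C^{1,\alpha}$ for some $\alpha>0$, and that $h\asymp d^{1/p}$ near $F$ at $t=0$, where $0<p<1$. Then $h\asymp d^{1/p}$, all derivatives of $h/d^{1/p}$ with respect to $(\log d,\vartheta,t)$ are bounded, and $g=h^p$ satisfies $(\star)$. Near $F_t$, the hypersurface $\Sigma_t$ is of class $C^{\ell,\gamma}$, where $\ell+\gamma=1/p$ and $0<\gamma\le1$, and of no higher class.
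\item[(c)] Suppose that at $t=0$ the function $g$ is $C^\infty$ up to $\Gamma_0$ and satisfies $(\star)$. If $2/p$ is an integer, then $g$ is $C^\infty$ up to $\Gamma_t$. Otherwise $g(\cdot,t)$ is of H\"older class $C^{2/p-1}$ up to $\Gamma_t$, and of no higher class.
\end{enumerate}
\end{theorem}

In \cite{CD}, smoothness up to the interface is established in weighted spaces, where each normal derivative carries a power of the distance. Part (b) gives this kind of smoothness for the whole life of the flat side, and it produces $(\star)$ instead of assuming it. Part (c) shows that ordinary smoothness holds only when $2/p\in\mathbb N$. At the last moment the order of contact jumps.

\begin{theorem}\label{t:foc}
Under the assumptions of Theorem \ref{t:int}(b), let $y_0$ be the point to which $F_t$ shrinks. Put
\[
\Lambda=\frac n{k(k-1)},\qquad c(b)=\frac2b+1+\Lambda+\Lambda b,\qquad c_p=\min_{0<b\le p/(1-p)}c(b).
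\]
Then $h(y,T(F))=|y-y_0|^{1+c_p+o(1)}$ as $y\to y_0$.
\end{theorem}

For the HMCF in $\R^3$ this exponent is $\frac2p+\frac1{1-p}$ if $p\le2-\sqrt2$, and $3+2\sqrt2$ otherwise.

\smallskip
\noindent\emph{Sketch of the proof.} The homogeneous support function solves an equation whose form does not depend on the dimension. The support function of a face is a blow-up of that of the body, and this is the reason for (i). The support function is also concave in $\sqrt t$. This bounds the speed from both sides in every direction in which the body has moved, and an interior estimate then gives smoothness. Near a flat side the equation becomes uniformly parabolic on a half cylinder, with $\log|Dh|$ as the axial variable. The exponent $c_p$ is the speed of a front on this cylinder.

Section \ref{s:supp} introduces the support function, and section \ref{s:faces} treats the faces. Section \ref{s:est} contains the interior estimates, and section \ref{s:main} the proof of the Main Theorem. Theorems \ref{t:int} and \ref{t:foc} are proved in sections \ref{s:int} and \ref{s:foc}.

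\section{The support function and viscosity solutions}\label{s:supp}

Put $N=n+1$ and $m=n-k+1$. We keep $m$ fixed when we pass to subspaces, so in dimension $N-i\ge m+1$ ``the flow'' is the $Q_{k-i}$ flow. A convex body is \emph{regular} if its boundary is smooth with positive principal curvatures.

We use two known facts about these flows. First, a regular body $L$ evolves through regular bodies $L_t$, which shrink to a point at a finite time $T(L)$ and converge smoothly to a ball after rescaling \cite{GH,Hu,A1,A3}. Second, the mean curvature flow ($k=1$) moves any convex body into its interior instantly. This follows from \cite{EH} and the strong maximum principle; see also \cite{AMZ}.

The support function $u(x,t)=\max_{P\in L_t}\langle P,x\rangle$ is homogeneous of degree one in $x\in\R^N$. For $|x|=1$ the eigenvalues of $D^2u$ are $0$ and the principal radii. Hence, for $x\neq0$,
\begin{equation}\label{e:u}
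u_t=G(D^2u),\qquad G=-\frac1f,\qquad f=\frac{\sigma_m}{\sigma_{m-1}}.
\end{equation}
The functions $f$ and $G$ are concave and strictly increasing on the cone of symmetric matrices $\cC=\{\sigma_1,\dots,\sigma_m>0\}$; see \cite{HS}. This cone contains all nonnegative matrices of rank at least $m$. Let such a matrix have eigenvalues $r_1\ge\dots\ge r_N\ge0$, and let subscripts on $f$ and $G$ denote derivatives in the eigenvalues. Then
\[
f_i=\frac{\sigma_{m-1}(r|i)^2-\sigma_m(r|i)\sigma_{m-2}(r|i)}{\sigma_{m-1}(r)^2},
\]
where $r|i$ omits the $i$th entry. Newton's inequality and $\sigma_j\asymp r_1\cdots r_j$ give
\begin{equation}\label{e:alg}
f\asymp r_m,\qquad f_i\asymp(1+r_i/r_m)^{-2},\qquad 0<G_i\le G^2 .
\end{equation}

\begin{lemma}\label{l:low}
Let $L\subset\R^N$ be regular. Let $L'\subset\Int L$ be a regular body in an affine subspace $E$ of dimension at least $m+1$, evolving within $E$. Then $T(L')<T(L)$, and $L'_t\subset\Int L_t$ for $t<T(L')$.
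\end{lemma}

\begin{proof}
Assume $0\in E$. The support functions $u$ of $L_t$ and $v$ of $L'_t$ both solve \eqref{e:u}, the latter for $x\notin E^\perp$. Suppose that $u-v$ attains a positive minimum $\delta$ on the unit sphere at $x$. There $u-\delta|x|$ touches the convex function $v$ from above. So $v$ is differentiable at $x$, which forces $x\notin E^\perp$, and $D^2u\ge D^2v$ at $x$. Thus $(u-v)_t\ge0$ at $x$, and the minimum is nondecreasing in time.
\end{proof}

Let $\Omega\subset\R^N$ be any nonempty compact convex set. Choose regular bodies $L^j$ with $L^{j+1}\subset\Int L^j$ and $\bigcap L^j=\Omega$, and define
\[
T(\Omega)=\lim_jT(L^j),\qquad \Omega_t=\bigcap_jL^j_t\quad(0\le t\le T(\Omega)).
\]
By Lemma \ref{l:low} these sets are nonempty and independent of the choice of $L^j$, and the flow preserves inclusions. It commutes with rigid motions and satisfies $(\lambda\Omega)_{\lambda^2t}=\lambda\Omega_t$ and $(\Omega_s)_t=\Omega_{s+t}$. On regular bodies it is the classical flow. The support function $u$ of $\Omega_t$ is the decreasing limit of the support functions $u^j$ of $L^j_t$.

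The next lemma is a form of Andrews' Harnack inequality \cite{A2}.

\begin{lemma}\label{l:conc}
The function $u(x,\cdot)$ is a nonincreasing concave function of $\sqrt t$. For $t<T(\Omega)$, $u$ is continuous, $u^j\to u$ locally uniformly, and $\Omega_t$ has the same affine hull as $\Omega$. Wherever $u_t$ exists, and for $0<t<t'\le T(\Omega)$,
\begin{equation}\label{e:speed}
\frac{u(x,0)-u(x,t)}{2t}\le-u_t(x,t)\le\frac{u(x,t)-u(x,t')}{2\sqrt t\,(\sqrt{t'}-\sqrt t)}.
\end{equation}
\end{lemma}

\begin{proof}
For a regular solution, $\omega=-u_t$ satisfies $\omega_t=G^{ij}\omega_{ij}$. Concavity of $f$ gives $\omega_{tt}\ge G^{ij}\omega_{tij}+2\omega_t^2/\omega$. Hence $Z=\omega+2t\omega_t$ satisfies $Z_t\ge G^{ij}Z_{ij}+2(\omega_t/\omega)Z$. The maximum principle on the sphere gives $Z\ge0$, which is the asserted concavity. It passes to the limit and implies \eqref{e:speed}.

Concavity also gives $\Omega_t\supset(1-\lambda)\Omega+\lambda\Omega_{T(\Omega)}$ with $\lambda=\sqrt{t/T(\Omega)}$. This yields the statement on affine hulls and continuity at $t=0$. Dini's theorem gives the uniform convergence.
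\end{proof}

A \emph{viscosity solution} in the sense of \cite{CDS} is a family of convex bodies that obeys the comparison principle with regular solutions from inside and outside. If $0\in\Int\Omega$ and $\lambda<1$, then $\lambda L^j\subset\Omega\subset L^j$ for large $j$. So any viscosity solution lies between $\lambda\Omega_{t/\lambda^2}$ and $\Omega_t$. Thus $\Omega_t$ is the unique one, as is known from \cite{AMZ,CDS}.

\section{Comparison principle and the motion of the faces}\label{s:faces}

Let $k\ge2$, and let the compact convex set $\Omega\subset\{z\ge0\}$ meet $\Pi=\{z=0\}$. For $\xi\in\R^n$ put $\rho=|\xi|$ and
\[
U(\xi,t)=u((\xi,-1),t)=\sup_y\big(\langle y,\xi\rangle-h(y,t)\big),
\]
where $h=+\infty$ outside the projection of $\Omega_t$. By homogeneity, \eqref{e:u} becomes
\begin{equation}\label{e:U}
U_t=G(J\,D^2U\,J),\qquad J=(I+\xi\otimes\xi)^{1/2}.
\end{equation}
Sub- and supersolutions $B$ of \eqref{e:U} are understood to be smooth, with $JD^2BJ\in\cC$.

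\begin{lemma}\label{l:comp}
Let $\cO$ be a bounded relatively open subset of $\R^n\times(t_0,t_1]$, where $t_1<T(\Omega)$, and let $B\in C(\overline\cO)$. If $B$ is a supersolution in $\cO$ and $U\le B$ on $\overline\cO\setminus\cO$, then $U\le B$ in $\cO$. The same holds for subsolutions, with the inequalities reversed.
\end{lemma}

\begin{proof}
The equation is invariant under adding constants. Apply the classical maximum principle to the smooth approximations $U^j$, and let $j\to\infty$.
\end{proof}

\begin{lemma}\label{l:bar}
Let $v(\xi,t)$ be the support function of a solution in $\Pi$ that is regular for $t>0$. Suppose that $S(t)=\max_{\rho=1}|v_t|$ is square integrable near $t=0$. For $a,\beta>0$, the functions
\[
v+a\rho^{1+\beta}\qquad\text{and}\qquad v+a\exp\Big(N(1+\beta)^2\int_0^tS^2\Big)\rho^{1+\beta}
\]
are respectively a subsolution and a supersolution of \eqref{e:U} in $0<\rho<1$.
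\end{lemma}

\begin{proof}
Since $D^2v\,\xi=0$, we have $JD^2vJ=D^2v$, so $v$ solves \eqref{e:U}. The matrix $X=JD^2(\rho^{1+\beta})J$ is positive, with trace at most $N(1+\beta)^2\rho^{\beta-1}$. By monotonicity, concavity and \eqref{e:alg},
\[
v_t\le G(D^2v+aX)\le v_t+aS^2\rho^2\operatorname{tr}X\qquad\text{for all }a>0.\qedhere
\]
\end{proof}

\begin{prop}\label{p:face}
Let $F=\Omega\cap\Pi$, and define $F_t$ and $T(F)$ by the flow within $\Pi$. Then $T(F)\le T(\Omega)$. For $t<T(\Omega)$, the set $\Omega_t\cap\Pi$ equals $F_t$ if $t\le T(F)$, and is empty otherwise.
\end{prop}

\begin{proof}
If $L$ is regular and $\Omega\subset\Int L$, choose a regular body $L'\subset\Pi\cap\Int L$ containing $F$ in its relative interior. Lemma \ref{l:low} gives $T(F)<T(L)$ and $F_t\subset L_t$. Hence $T(F)\le T(\Omega)$ and $F_t\subset\Omega_t$.

Conversely, let $L'\subset\Pi$ be any regular body with $F$ in its relative interior, and let $v$ be the support function of $L'_t$. As $\rho\to0$, $U(\xi,0)$ differs from the support function of $F$ by $o(\rho)$. So $U(\xi,0)\le v(\xi,0)+a\rho^2$ on $\rho\le1$ if $a$ is large.

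Fix $t_1<\min\{T(L'),T(\Omega)\}$. For large $a$, the supersolution of Lemma \ref{l:bar} with $\beta=1$ also dominates $U$ on $\rho=1$ for $t\le t_1$. It does so at $\xi=0$ as well, because $U(0,t)\le0$. Therefore $U\le v+C\rho^2$. If $(y,0)\in\Omega_t$, then $\langle y,\xi\rangle\le v+C\rho^2$ for small $\xi$, and so $y\in L'_t$. This proves that $\Omega_t\cap\Pi=F_t$ for $t\le T(F)$.

If $t>T(F)$, choose $L'$ with $T(L')<t$. A point of $\Omega_t\cap\Pi$ lies in $L'_s$ for all $s<T(L')$, so it is the point to which $L'$ shrinks. The same applies to every small translate of $L'$, which is impossible.
\end{proof}

Take $\Omega=F$ and iterate. It follows that the flow of a set may be computed in any affine subspace of dimension at least $m+1$ that contains it. If $\dim F\le m$, then $F$ lies in the boundary of a convex body in $\R^{m+1}$, where the flow is the mean curvature flow. As that body moves into its interior instantly, $T(F)=0$. If $\dim F\ge m+1$, then $F$ contains a ball of its affine hull, so $T(F)>0$.

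\section{Interior estimates}\label{s:est}

In this section $u$ is any smooth solution of \eqref{e:u} that is convex in $x$, not necessarily homogeneous. We write $\cL=\partial_t-G^{ij}\partial_{ij}$.

\begin{prop}\label{p:est}
Suppose that $|Du|\le M$ and $M^{-1}\le-u_t\le M$ in $B_3\times[-1,0]$. Then all derivatives of $u$ of positive order at $(0,0)$ are bounded in terms of $N$, $M$ and the order.
\end{prop}

By translations and the scalings $\lambda^{-1}u(\lambda x,t)$ and $\lambda^{-1}u(x,\lambda^2t)$, this gives interior estimates in any cylinder. We combine a Jacobi inequality with the Legendre--Lewy transform, as Shankar and Yuan \cite{SY} and Lu \cite{Lu} did for elliptic equations. The next lemma is a variant of the concavity inequalities of Tsai \cite{Ts} and of Li and Wu \cite{LW}. We prove it in the form needed here.

\begin{lemma}\label{l:J}
There is $R=R(N)$ such that, if $r_1\ge\dots\ge r_N\ge0$ and $r_1\ge Rf(r)>0$, then for all $X\in\R^N$
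\begin{equation}\label{e:J}
-\sum_{i,j}G_{ij}X_iX_j+\frac2{r_1}\sum_{i>1}G_iX_i^2\ge\frac54\,\frac{G_1X_1^2}{r_1}.
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity let $f=1$. Let dots denote derivatives along the line $r+sX$. The left side of \eqref{e:J} is then
\[
E=-\ddot f+2\dot f^2+2r_1^{-1}\sum_{i>1}f_iX_i^2 .
\]
Suppose the lemma fails along a sequence with $r_1\to\infty$. We may assume that $r_1,\dots,r_l\to\infty$ and that $\lambda=(r_{l+1},\dots,r_N)$ converges. By \eqref{e:alg}, $j=m-l\ge1$, and the limit of $\lambda$ has at least $j$ positive entries.

Put $\kappa_i=1/r_i$ for $i\le l$, and $\bar\kappa=\sum\kappa_i$. Dividing $\sigma_m$ and $\sigma_{m-1}$ by $r_1\cdots r_l$ gives
\[
f=Q(\lambda)-c(\lambda)\bar\kappa+\mathcal E(\kappa,\lambda),\qquad Q=\frac{\sigma_j}{\sigma_{j-1}},\qquad c=Q^2-\frac{\sigma_{j+1}}{\sigma_{j-1}}.
\]
Here $\mathcal E$ is smooth and vanishes to second order at $\kappa=0$. We have $Q\to1$, and $c\asymp1$ by Newton's inequality. Put
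\[
\alpha_i=\dot\kappa_i/\sqrt{\kappa_i},\qquad \eta=\dot\lambda,\qquad S=|\alpha|^2+\bar\kappa|\eta|^2 .
\]
Then $\ddot\kappa_i=2\alpha_i^2$, $\ddot{\mathcal E}=O(\bar\kappa S)$ and $\dot f=\dot Q+O(\sqrt{\bar\kappa S})$. The right side of \eqref{e:J} is $\frac54(c+o(1))\alpha_1^2$, and
\begin{equation}\label{e:E}
E\ge-\ddot Q+\dot Q^2+\sum_{i\le l}\big(2c\alpha_i^2+2\dot c\sqrt{\kappa_i}\,\alpha_i+\kappa_i\ddot c\big)+2\kappa_1\sum_{i>l}f_iX_i^2-o(S).
\end{equation}

\emph{Case $j\ge2$.} We claim that at the limit point $\ddot Q=0$ only if $\eta$ is parallel to $\lambda$. As in \cite{HS}, write $jQ=\sum_i\lambda_ia_i/(\lambda_i+a_i)$, where $a_i=(\sigma_{j-1}/\sigma_{j-2})(\lambda|i)$ is positive and concave. Then
\[
-j\ddot Q=\sum_i\frac{2(a_i\eta_i-\lambda_i\dot a_i)^2}{(\lambda_i+a_i)^3}-\sum_i\frac{\lambda_i^2\,\ddot a_i}{(\lambda_i+a_i)^2}.
\]
For $j=2$, the vanishing of the first sum gives the claim. For $j>2$ it follows by induction from the vanishing of both sums.

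Hence $-\ddot Q+\dot Q^2\ge\delta|\eta|^2$ for some $\delta>0$. This absorbs the terms containing $\dot c$ and $\ddot c$, so $E\ge(2c-o(1))|\alpha|^2$. This is a contradiction.

\emph{Case $j=1$.} Now $Q=\sigma_1(\lambda)$, $c=\frac12(Q^2+|\lambda|^2)\ge|\lambda|^2$, and $f_i\to1$ for $i>l$. Also $\dot c=Q\dot Q+\langle\lambda,\eta\rangle$ and $\ddot c\ge|\eta|^2$. The contribution of $Q\dot Q$ to \eqref{e:E} is absorbed by $\dot Q^2$, up to $o(S)$. Therefore
\[
E\ge\sum_{i\le l}\big(2c\alpha_i^2-2\sqrt{c\kappa_i}\,|\eta||\alpha_i|+\kappa_i|\eta|^2\big)+2\kappa_1|\eta|^2-o(S).
\]
Bound the middle term by $\frac12c\alpha_1^2+2\kappa_1|\eta|^2$ for $i=1$, and by $\frac32c\alpha_i^2+\frac23\kappa_i|\eta|^2$ for $i>1$. We obtain
\[
E\ge\tfrac32c\alpha_1^2+\tfrac12c\sum_{1<i\le l}\alpha_i^2+\tfrac13\bar\kappa|\eta|^2-o(S),
\]
again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:est}]
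Let $r_1$ be the largest eigenvalue of $D^2u$, and put $\Phi=\max\{r_1,RM\}^{-1/4}$.

\emph{Step 1: $\cL\Phi\ge0$ in the viscosity sense.} Let a smooth function $\phi$ touch $r_1$ from above at a point where $r_1>RM$. Diagonalize $D^2u$ there, and let $\nu$ be the multiplicity of $r_1$. The standard formulas for the largest eigenvalue (see \cite[Lemma 5]{BCD}) give $\phi_t\le u_{11t}$ and
\[
u_{ijl}=\phi_l\delta_{ij}\quad(i,j\le\nu),\qquad \phi_{ll}\ge u_{11ll}+2\sum_{i>\nu}\frac{u_{1il}^2}{r_1-r_i}.
\]
In particular, $X_i=u_{ii1}$ satisfies $X_1=\phi_1$, and $X_i=\phi_i=0$ for $1<i\le\nu$. Differentiating \eqref{e:u} twice and using concavity,
\[
\cL u_{11}\le\sum_{i,j}G_{ij}X_iX_j-2\sum_{i>\nu}\frac{G_i-G_1}{r_1-r_i}\,\phi_i^2 .
\]
In the inequality for $\phi_{ll}$ keep only the terms with $l=1$ and $l=i$. By Lemma \ref{l:J},
\[
-\cL\phi\ge-\sum_{i,j}G_{ij}X_iX_j+2\sum_{i>\nu}\frac{G_i(X_i^2+\phi_i^2)}{r_1-r_i}\ge\frac5{4\phi}\sum_iG_i\phi_i^2 .
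\]
This says that $\cL(\phi^{-1/4})\ge0$.

\emph{Step 2: change of variables.} The map $Y_t(x)=x+Du(x,t)$ is a diffeomorphism onto its image and does not decrease distances. Its components are annihilated by $\cL$. So in the variables $(Y,t)$ we have $\cL=\partial_t-a^{ij}\partial_{Y_iY_j}$, where $(a^{ij})$ has eigenvalues $G_i(1+r_i)^2$. By \eqref{e:alg} these are $\asymp1$.

The point $x$ minimizes the uniformly convex function $u(\cdot,t)+\frac12|\cdot-Y_t(x)|^2$. Since $|u_t|\le M$, it follows that $Y_t(x)\in Y_{t'}(B_{1/2}(x))$ for $x\in B_2$ and $|t-t'|\le\delta:=1/(20M)$. The set $Z=Y_0(\overline{B}_1)$ is connected and has diameter at most $2+2M$. For $-\delta\le t\le0$, it contains $Y_t(B_{1/2})$, and its $1$-neighborhood lies in $Y_t(B_3)$.

\emph{Step 3: conclusion.} By the gradient bound, $\int_{B_{1/2}}\Delta u\le C$ at each time. So $r_1\le C$ on half of $B_{1/2}$, and $Y_t$ does not decrease measure. Hence $\Phi\ge c$ on a subset of $Z\times[-\delta,-\delta/2]$ of measure at least $c$. Apply the Krylov--Safonov weak Harnack inequality for viscosity supersolutions \cite{Wa} along a chain of boundedly many cylinders centered on $Z$. This gives $\Phi\ge c$ on $Z\times\{0\}$, so $D^2u(0,0)$ is bounded.

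By translation and scaling, $D^2u$ stays in a compact convex subset of $\cC$ on a smaller cylinder. The Evans--Krylov and Schauder estimates \cite{Kr} finish the proof.
\end{proof}

We also need a constant rank theorem of the type proved by Caffarelli and Friedman \cite{CF} and by Bian and Guan \cite{BG}. For \eqref{e:u} the argument is short.

\begin{lemma}\label{l:rank}
If $D^2u\in\cC$, then the rank of $D^2u(\cdot,t)$ is locally constant.
\end{lemma}

\begin{proof}
Let the rank at $(x_0,t_0)$ be $l$, with $m\le l<N$. Nearby, the sum $\phi=\sum_{\alpha>l}r_\alpha$ is smooth and nonnegative. At a point where $D^2u$ is diagonal,
\[
\cL\phi=\sum_{\alpha>l}\Big[G''(D^2u_\alpha,D^2u_\alpha)+2\sum_{i\le l}\sum_j\frac{G_ju_{ij\alpha}^2}{r_i-r_\alpha}\Big].
\]
Since $u_{ee}\ge0$, we have $|Du_{ee}|^2\le Cu_{ee}$ for every unit vector $e$. Hence $u_{j\alpha\beta}=O(\sqrt\phi)$ for $\alpha,\beta>l$.

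With an error $O(\phi)$ we may replace $r_{l+1},\dots,r_N$ by $0$ in the coefficients. Let $X$ be the upper left $l\times l$ block of $D^2u_\alpha$. The other entries enter $G''$ either quadratically or through $\sum_{\beta>l}u_{\beta\beta\alpha}=\phi_\alpha$. So the bracket is at least
\[
G''(X,X)+2\sum_{i,j\le l}\frac{G_jX_{ij}^2}{r_i}-C(\phi+|D\phi|).
\]
The first two terms have a nonnegative sum, because $G(A^{-1})=-\sigma_{l-m+1}(A)/\sigma_{l-m}(A)$ is convex on positive $l\times l$ matrices. By the strong maximum principle, $\phi(\cdot,t_0)=0$ near $x_0$.
\end{proof}

\section{The proof of the Main Theorem}\label{s:main}

Part (i) was proved in section \ref{s:faces}, except for the statement that $F_t$ shrinks to a point. That is (iii) for $F$.

\emph{Proof of} (ii). Consider the open set
\[
\cR=\{(x,t):0<t<T,\ u(x,t)<u(x,0)\},
\]
with time slices $\cR_t$. By \eqref{e:speed}, the speeds $-u^j_t$ are bounded above and below near each point of $\cR$, uniformly for large $j$. By Proposition \ref{p:est}, $u$ is a smooth solution of \eqref{e:u} on $\cR$, with $D^2u\in\cC$.

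Let $x_0\in\cR_t$ and $P=Du(x_0,t)$. Let $\mathcal N=\{x:u(x,t)=\langle P,x\rangle\}$ be the normal cone of $\Omega_t$ at $P$. It contains no line, because $\Omega_t$ has nonempty interior. Near any $x\in\mathcal N\cap\cR_t$, the cone $\mathcal N$ coincides with the level set $\{Du=P\}$. By Lemma \ref{l:rank} this is a manifold without boundary, of dimension $N-\operatorname{rank}D^2u(x,t)$. So every such $x$ is a relative interior point of $\mathcal N$.

On the other hand, $u(\cdot,0)-u(\cdot,t)$ is sublinear on $\mathcal N$ and positive at $x_0$. It is therefore positive on some extreme ray of $\mathcal N$. That ray lies in $\cR_t$, hence in the relative interior of $\mathcal N$. Thus $\mathcal N$ is a single ray, and $D^2u(x_0,t)$ has rank $n$.

Moreover $P\notin\Sigma_0$, since a normal to $\Omega$ at $P$ would belong to $\mathcal N\setminus\cR_t$. Conversely, every normal to $\Omega_t$ at a point of $\Int\Omega$ belongs to $\cR_t$. So $Du(\cdot,t)$ maps $\cR_t\cap S^n$ diffeomorphically onto $\Sigma_t\setminus\Sigma_0$, which proves (ii). The argument also shows that
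\begin{equation}\label{e:normals}
\text{at a point of $\Sigma_t\cap\Sigma_0$, the bodies $\Omega_t$ and $\Omega$ have the same normals.}
\end{equation}

\emph{Proof of} (iii). We use induction on the dimension, with $m$ fixed, and include the statement that $\Omega_t\subset\Int\Omega$ for $t>T_*$. We first show that $T(F)<T$ for each face $F$. This is clear if $T(F)=0$, which covers $N=m+1$.

Otherwise, by induction, there is $t\in(0,T(F))$ such that $F_t$ lies in the relative interior of $F$. By \eqref{e:normals}, $\Omega_t$ has the same normal cone $\mathcal N$ at all points of $F_t$. The support functions of $\Omega_t$ and $F_t$ therefore agree exactly on $\mathcal N$. Choose $a$ with $\langle a,x\rangle<0$ on $\mathcal N\setminus\{0\}$. By compactness of the sphere, $F_t+\varepsilon a\subset\Int\Omega_t$ for small $\varepsilon>0$. So $\Omega_t$ contains a slightly dilated copy of $F_t$, and $T(F)<T$ follows by scaling.

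By (i), $x\in\cR_t$ if and only if $t>T(F)$, where $F$ is the face with normal $x$. Since $\cR$ is open, $T(F)$ is upper semicontinuous in $x\in S^n$. So it attains a maximum $T_*<T$. For $t>T_*$ we have $\Omega_t\subset\Int\Omega$, and $\Omega_t$ is regular by (ii). From then on the flow is the classical one, which shrinks to a round point.

\emph{Proof of} (iv). Here $m=1$ and $u_t\Delta u=-1$. For a regular body, $V_2$ is a dimensional multiple of $\int_{S^n}u\,\Delta u$; see \cite{Sc}. On homogeneous functions, $\Delta=\Delta_{S^n}+n$ is self-adjoint. So $dV_2/dt$ is a constant depending only on $n$. A ball of radius $r$ has $V_2=n\pi r^2$ and $(r^2)'=-2/n$, so this constant is $-2\pi$. Hence $T(L)=V_2(L)/2\pi$ for regular $L$. By continuity of $V_2$, the same holds for all compact convex sets. \qed

\section{Regularity up to the interface}\label{s:int}

We now prove Theorem \ref{t:int}. Let $v$ be the support function of $F_t$. For $0\le t<T(F)$ write
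\[
\xi=e^s\theta,\quad\theta\in S^{n-1},\qquad U=\rho\,w,\qquad v=\rho\,w^\circ(\theta,t),\qquad\psi=w-w^\circ .
\]
Since $U$ is convex and $U(0,t)=0$, the function $w$ is nondecreasing in $s$. By (i), $\psi\downarrow0$ as $s\to-\infty$. By Dini's theorem the convergence is uniform on $[0,t_1]$ for each $t_1<T(F)$.

In the polar frame, with $\nabla$ the connection of $S^{n-1}$, we have $J=\operatorname{diag}(1,\dots,1,\sqrt{1+\rho^2})$ and
\[
\rho\,D^2U=M[w]:=\begin{pmatrix}\nabla^2w+(w+w_s)I&\nabla w_s\\ \nabla w_s^{\,T}&w_{ss}+w_s\end{pmatrix}.
\]
The matrix $M^\circ=M[w^\circ]$ is block diagonal with last entry $0$. So \eqref{e:U} reads
\begin{equation}\label{e:psi}
\psi_t=G(M^\circ+JM[\psi]J)-G(M^\circ).
\end{equation}
Where $U$ is smooth and strictly convex, the hypersurface is recovered from
\begin{equation}\label{e:back}
y=y^\circ+(\psi+\psi_s)\theta+\nabla\psi,\quad h=\rho\,\psi_s,\quad Dh=\rho\,\theta,\quad D^2h=\rho\,M[w]^{-1}.
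\end{equation}
Here $y^\circ(\theta,t)$ is the point of $\Gamma_t$ with normal $\theta$.

We write $O_\infty(e^{as})$ for a function all of whose derivatives in $(s,\theta,t)$, including that of order zero, are $O(e^{as})$ as $s\to-\infty$, locally uniformly in $t\in(0,T(F))$.

\begin{lemma}\label{l:cyl}
Let $I\subset(0,T(F))$ be a compact interval. For some $s_0$, the function $\psi$ is a positive solution on $(-\infty,s_0]\times S^{n-1}\times I$ of a linear, homogeneous, uniformly parabolic equation whose coefficients are $O_\infty(1)$.
\end{lemma}

\begin{proof}
Enlarge $I$ slightly. For $t\in I$ the set $F_t$ lies in the interior of $F$, so $v(\xi,0)-v(\xi,t)\ge c\rho$. Hence $U(\xi,0)-U(\xi,t)\ge c\rho/2$ for small $\rho$, and these directions belong to $\cR$. Also $|U|\le C\rho$ for all $t<T(F)$. Now \eqref{e:speed} gives $-U_t\asymp\rho$.

Apply Proposition \ref{p:est} to $\lambda^{-1}u((\xi,-1)+\lambda x,t)$ with $\lambda=\rho/10$. It follows that $w=O_\infty(1)$, and that $JM[w]J$ stays in a compact subset of $\cC$. So does $M^\circ$. Integrating $G'$ along the segment between these matrices turns \eqref{e:psi} into the required linear equation.

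Finally, if $\psi$ vanished at some point, a direction in $\cR_t$ would be normal to $\Omega_t$ at a point of $F_t\subset\Sigma_0$. This contradicts \eqref{e:normals}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:int}(a)]
For $d>0$, Legendre duality gives
\begin{equation}\label{e:dual}
\sup_{\rho>0}\rho\,(d-\max_\theta\psi)\le h\le\sup_{\rho>0}\rho\,(d-\min_\theta\psi).
\end{equation}
Join a fixed point of the cylinder, at a slightly earlier time, to $(s,\theta,t)$ by a chain of $O(s^2)$ parabolic cylinders of radius $\asymp1/|s|$. Lemma \ref{l:cyl} and Harnack's inequality \cite{Kr} give $\psi\ge ce^{-Cs^2}$ for $s\le s_0-1$. So for small $d$, only values $s\le-c|\log d|^{1/2}$ contribute to the right side of \eqref{e:dual}. This gives the upper bound. With convexity and (ii), it shows that $\Sigma_t$ is $C^1$ near $F_t$. Positivity of $h$ follows from (i).

For the cylinder, $\psi=0$ at $t=0$. Lemmas \ref{l:comp} and \ref{l:bar} give $\psi\le C\exp(C(1+\beta)^2+\beta s)$ for $s\le0$ and every $\beta>0$, with $C$ independent of $\beta$. Taking $\beta$ to be a small multiple of $|s|$ yields $\psi\le e^{-cs^2}$ for large $|s|$. Now use the left side of \eqref{e:dual}, with $e^{-cs^2}=d/2$.
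\end{proof}

From now on put $q=1/p$ and $\beta=p/(1-p)$, so that $q\beta=1+\beta$.

\begin{proof}[Proof of Theorem \ref{t:int}(b)]
\emph{Step 1: growth.} Since $\Gamma_0\in C^{1,\alpha}$, the set $F$ contains, for small $r$, a ball of radius $r$ within distance $Cr^{1+\alpha}$ of any given supporting plane. Comparison with this ball for $r=t^{1/(2+\alpha)}$ gives $w^\circ(\theta,0)-w^\circ(\theta,t)\le Ct^{(1+\alpha)/(2+\alpha)}$. By \eqref{e:speed} with $t'=4t$, we get $S(t)\le Ct^{-1/(2+\alpha)}$ for small $t$. So Lemma \ref{l:bar} applies to $v$.

The Legendre transform of $a\,d^q$ is $v+a'\rho^{1+\beta}$ with $a'>0$. Hence the hypothesis gives $\psi(\cdot,0)\asymp e^{\beta s}$ for $s\le0$. On $\{s=0\}\times S^{n-1}\times[0,t_1]$ the function $\psi$ is continuous and positive. Lemmas \ref{l:comp} and \ref{l:bar} therefore give
\begin{equation}\label{e:growth}
\psi\asymp e^{\beta s}\qquad\text{for }s\le0,\quad 0\le t\le t_1<T(F).
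\end{equation}
By Lemma \ref{l:cyl} and the Schauder estimates, $\psi=O_\infty(e^{\beta s})$.

\emph{Step 2: non-degeneracy.} The function $\chi=\psi_{ss}+\psi_s=\rho\,U_{\rho\rho}$ is nonnegative. We claim that $\chi\asymp e^{\beta s}$ as $s\to-\infty$. We have
\[
\psi_s=\int_{-\infty}^se^{s'-s}\chi\,ds',\qquad \psi\le\int_{-\infty}^s\chi\,ds',\qquad \chi\le Ce^{\beta s}.
\]
So by \eqref{e:growth} there are $L,c>0$ such that $\max_{[s-L,s]}\chi(\cdot,\theta,t)\ge ce^{\beta s}$.

Expanding \eqref{e:psi} gives
\[
\psi_t=G'(M^\circ):M[\psi]+O_\infty(e^{(\beta+\delta)s}),\qquad\delta=\min\{\beta,2\}.
\]
The coefficients of the linear part do not depend on $s$, so $\chi$ satisfies an equation of the same form. Apply Harnack's inequality on $[s-L-1,s+1]\times S^{n-1}$, with the lower bound for the maximum taken at a slightly earlier time. This gives $\chi\ge c'e^{\beta s}-Ce^{(\beta+\delta)s}$, and the claim follows. In particular $\psi_s\asymp e^{\beta s}$.

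\emph{Step 3: return to $h$.} By (a), every point with small $d>0$ is given by \eqref{e:back} with $\rho$ small. The coordinates $(d,\vartheta)$ extend smoothly across $\Gamma_t$, so
\[
d=\psi+\psi_s+O_\infty(e^{2\beta s}),\qquad\vartheta=\theta+O_\infty(e^{\beta s}).
\]
Thus $d\asymp e^{\beta s}$, $\log d-\beta s=O_\infty(1)$, and $\partial_s\log d\asymp1$ by Step 2. So the change of variables $(s,\theta,t)\mapsto(\log d,\vartheta,t)$ and its inverse have bounded derivatives of all positive orders. Since
\[
h/d^q=(e^{-\beta s}\psi_s)\,(e^{-\beta s}d)^{-q},
\]
the assertions on $h/d^q$ follow. They imply $|D^jh|\le C_jd^{q-j}$, so $h\in C^{\ell,\gamma}$. No higher class is possible, because $h=0$ on $F_t$ and $h\ge cd^q$ outside.

Finally, $|Dg|=ph^{p-1}\rho\asymp1$. The second fundamental form of a level set of $g$ is the tangential block of $M[w]^{-1}$. Its inverse is
\[
\nabla^2w+(w+w_s)I-\chi^{-1}\nabla\psi_s\otimes\nabla\psi_s=\nabla^2w^\circ+w^\circ I+O(e^{\beta s}),
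\]
which is positive and bounded. This gives $(\star)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:int}(c)]
The hypotheses of (b) hold, and $F$ is regular, so $w^\circ$ is smooth up to $t=0$. Put $\zeta=\rho^\beta$, so that $\rho^2=\zeta^{2q-2}$. At $t=0$ we have
\[
\theta=\frac{Dg}{|Dg|},\qquad\zeta=g\,(q|Dg|)^\beta,\qquad w=\langle y,\theta\rangle-\frac g{q|Dg|}.
\]
By $(\star)$, the map $y\mapsto(\zeta,\theta)$ is a diffeomorphism up to $\Gamma_0$. So $\psi(\cdot,0)$ is smooth in $(\zeta,\theta)$ up to $\zeta=0$. Its first Taylor coefficient in $\zeta$ is positive, by \eqref{e:growth}.

\emph{Step 1: a formal solution.} Let $\mathcal A=\{i+j(2q-2):i\ge1,\ j\ge0\text{ integers}\}$. We look for a formal solution $\sum_{a\in\mathcal A}\psi_a(\theta,t)\zeta^a$ of \eqref{e:psi}. Write $M[\zeta^a\varphi]=\zeta^aM_a[\varphi]$ for functions $\varphi(\theta)$. The right side of \eqref{e:psi} is a smooth function of $M[\psi]$ and $\rho^2$, and it vanishes when $M[\psi]=0$. Its Taylor expansion gives
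\[
\partial_t\psi_a=G'(M^\circ):M_a[\psi_a]+R_a,
\]
where $R_a$ depends only on the $\psi_b$ with $b<a$.

These are linear parabolic equations on $S^{n-1}$, which we solve successively on $[0,T(F))$. The initial value of $\psi_a$ is the Taylor coefficient of $\psi(\cdot,0)$ if $a$ is an integer, and zero otherwise. Since $R_1=0$, we have $\psi_1>0$.

If $2q\notin\mathbb N$, the least non-integer in $\mathcal A$ is $a=2q-1$. The only contribution to this $R_a$ comes from the factor $1+\rho^2$ in the last entry of $JM[\psi_1\zeta]J$. So $R_a=G^{nn}(M^\circ)\beta(1+\beta)\psi_1>0$, and
\begin{equation}\label{e:pos}
\psi_{2q-1}>0\qquad\text{for }0<t<T(F).
\end{equation}

\emph{Step 2: the formal solution is asymptotic.} Fix $t_1<T(F)$ and $A\in\mathcal A$ with $A>1$. Put $\Psi=\sum_{a<A}\psi_a\zeta^a$. On $[0,t_1]$ it solves \eqref{e:psi} up to an error $O(\zeta^A)$, and $|\psi-\Psi|\le C_1\zeta$ by \eqref{e:growth}. At $t=0$ we have $\psi-\Psi=O(\zeta^A)$. On $0<\zeta<\zeta_0$ consider
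\[
\Psi_\pm=\Psi\pm C_1\zeta_0\,e^{C_2t}(\zeta/\zeta_0)^A .
\]
The right side of \eqref{e:psi} is Lipschitz in $M[\psi]$ near $0$. Choose $C_2$ large in terms of this Lipschitz constant and $A$. Then choose $\zeta_0$ so small that $M[\Psi_\pm]=O(\zeta_0)$ lies in that neighborhood, and that $C_1\zeta_0^{1-A}$ exceeds the constants in the two $O(\zeta^A)$ terms.

The functions $\rho(w^\circ+\Psi_\pm)$ are then a supersolution and a subsolution that enclose $U$ on the parabolic boundary. By Lemma \ref{l:comp}, $\psi-\Psi=O(\zeta^A)$. This difference solves a linear equation as in Lemma \ref{l:cyl}, with source $O_\infty(\zeta^A)$. So the Schauder estimates give $\psi-\Psi=O_\infty(\zeta^A)$.

\emph{Step 3: return to $g$.} By \eqref{e:back},
\begin{equation}\label{e:g}
y=y^\circ+(\psi+\beta\zeta\psi_\zeta)\theta+\nabla\psi,\qquad g=\zeta\,(\beta\psi_\zeta)^p .
\end{equation}
If $2q\in\mathbb N$, then $\mathcal A=\mathbb N$, so $\psi$ is smooth in $(\zeta,\theta,t)$ up to $\zeta=0$. As $\psi_1>0$, the map $(\zeta,\theta)\mapsto y$ is a diffeomorphism up to $\zeta=0$, and $g$ is smooth up to $\Gamma_t$.

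Otherwise let $a=2q-1>1$. Both expressions in \eqref{e:g} are smooth up to terms $O_\infty(\zeta^a)$, so the same argument gives $g\in C^a$. Let $g^*(y)$ be the smooth function defined by \eqref{e:g} with $\psi$ replaced by $\sum_{j<a}\psi_j\zeta^j$. On $\Gamma_t$ its gradient is $(1+\beta)^{-1}\beta^p\psi_1^{p-1}\theta$.

To leading order, the term $\psi_a\zeta^a$ changes $\langle y,\theta\rangle$ by $(1+a\beta)\psi_a\zeta^a$, and $g$ by $pa\beta^p\psi_1^{p-1}\psi_a\zeta^a$. Since $pa-\frac{1+a\beta}{1+\beta}=-(1-p)$, we find
\[
g-g^*=-(1-p)\,\beta^p\psi_1^{p-1}\psi_a\,\zeta^a+o(\zeta^a).
\]
By \eqref{e:pos}, $g^*-g\asymp d^a$. As $a$ is not an integer, $g$ belongs to no higher H\"older class.
\end{proof}

\section{The vanishing time of the flat side}\label{s:foc}

We prove Theorem \ref{t:foc} with barriers of the kind used for the Kolmogorov--Petrovskii--Piskunov equation \cite{KPP}. Take $y_0=0$, and put
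\[
\mu=\frac m{n-m},\qquad r=r(t)=\sqrt{2\mu(T(F)-t)}.
\]
This is the radius of a ball in $\Pi$ that vanishes at time $T(F)$. Since $F_t$ shrinks to a round point, $w^\circ/r\to1$ smoothly, and $M^\circ/r\to\operatorname{diag}(1,\dots,1,0)$. At this matrix $G=-\mu$, $G_1+\dots+G_{n-1}=\mu$, and
\[
G_n=\mu^2-\frac{m(m-1)}{(n-m)(n-m+1)}=\mu\Lambda .
\]
For a constant $\gamma>0$ and a function $\Psi$ of $x=s-\gamma\log r$, put
\[
\mathcal P\Psi=2\Psi+(1+\Lambda-\gamma)\Psi'+\Lambda\Psi'',\qquad\|\Psi\|=|\Psi|+|\Psi'|+|\Psi''|.
\]
Note that $\mathcal Pe^{bx}=b(c(b)-\gamma)e^{bx}$. A direct computation gives
\begin{equation}\label{e:front}
G'(M^\circ):JM[r\Psi]J-\partial_t(r\Psi)=\frac\mu r\big(\mathcal P\Psi+o(1)\|\Psi\|\big),
\end{equation}
where $o(1)\to0$ as $t\to T(F)$ and $s\to-\infty$.

\emph{Lower bound for $h$.} Choose $b\le\beta$ with $c(b)=c_p$, and let $\gamma>c_p$ and $\Psi=Ae^{bx}$. By \eqref{e:front} and the concavity of $G$, the function $r\Psi$ is a supersolution of \eqref{e:psi} for $s\le s_0$ and $t_0\le t<T(F)$, where $s_0$ and $t_0$ do not depend on $A$. For large $A$ it dominates $\psi$ at $t=t_0$, by \eqref{e:growth}. It also does so at $s=s_0$, because $b\gamma>1$.

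By Lemma \ref{l:comp}, $w\le Cr$ when $\rho=r^\gamma$. As $U$ decreases in time, $U(\xi,T(F))\le C\rho^{1+1/\gamma}$ for small $\rho$. By duality, $h(y,T(F))\ge c|y|^{1+\gamma}$ for small $y$.

\emph{Upper bound for $h$.} Let $\gamma<c_p$ be close to $c_p$. The function $c(b)$ decreases up to its minimum at $b_*=\sqrt{2/\Lambda}$. We define $\Psi$ on an interval $I$ as follows.

If $\beta<b_*$, choose $b\in(\beta,b_*]$ with $c(b)<\gamma$, and put $\Psi=e^{\beta x}-e^{bx}$ on $I=(-\infty,0)$.

If $\beta\ge b_*$, write $\gamma=1+\Lambda+2\Lambda a$ with $0<a<b_*$, and put $\Psi=e^{ax}\cos^2\omega x$ on $I=\{|\omega x|<\pi/2\}$. For small $\omega>0$,
\[
\mathcal P\Psi=e^{ax}\big(2\Lambda\omega^2\sin^2\omega x+(2-\Lambda a^2-2\Lambda\omega^2)\cos^2\omega x\big)\ge ce^{ax}.
\]

In both cases $0<\Psi\le Ce^{\beta x}$ on $I$, $\Psi$ vanishes at the ends of $I$, $\|\Psi\|$ is bounded, and $\mathcal P\Psi\ge\varepsilon\|\Psi\|$ for some $\varepsilon>0$. For $\delta r\Psi$, the nonlinear remainder in \eqref{e:psi} is $O(\delta^2\|\Psi\|^2/r)$. So by \eqref{e:front}, $\delta r\Psi$ is a subsolution on $\{x\in I,\ t_0<t<T(F)\}$ if $t_0$ is close to $T(F)$ and $\delta$ is small.

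After decreasing $\delta$, it lies below $\psi$ on the parabolic boundary, by \eqref{e:growth} and $\psi\ge0$. Fix $x_0\in I$. Lemma \ref{l:comp} gives $\eta\in(0,1/3)$ such that, for $t$ near $T(F)$,
\[
w\ge(1+3\eta)\,r\qquad\text{for }\rho\ge\rho_t:=e^{x_0}r^\gamma .
\]
Since $U\ge0$, duality gives $h(y,t)\le2r\rho_t$ for $|y|\le(1+3\eta)r$.

Fix a point of $\Omega_{T(F)}$ with $z>0$, which exists by (iii), and join it to each of these points $(y,h(y,t))$. The segments cross the plane $z=2r\rho_t$ within horizontal distance $O(r\rho_t)=o(r)$ of $y$. So the slice of $\Omega_t$ by this plane contains the disc $|y|\le(1+\eta)r$.

By section \ref{s:faces}, this disc evolves by the flow within its own plane and stays inside the body. At time $T(F)$ its radius is $r\sqrt{(1+\eta)^2-1}\ge\sqrt\eta\,r$. Hence $h(y,T(F))\le Cr^{1+\gamma}$ for $|y|\le\sqrt\eta\,r$ and all small $r$. That is, $h(y,T(F))\le C|y|^{1+\gamma}$ for small $y$.

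Letting $\gamma\to c_p$ in the two bounds completes the proof. \qed

\end{document}
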